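\documentclass[a4paper,11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tw}{\mathrm{tw}}
\newcommand{\sk}{\mathrm{sk}}
\newcommand{\reach}{\mathrm{reach}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\NL}{\mathsf{NL}}

\title{Definability Equals Recognizability, Uniformly:\\
One Formula for Optimal Tree Decompositions of All Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Courcelle conjectured that recognizable properties of graphs of bounded
treewidth are definable in counting monadic second order logic (CMSOL).
Jaffke and Bodlaender proved this for $k$-outerplanar graphs, and Boja\'nczyk
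and Pilipczuk proved it in general. Both proofs define a tree decomposition
inside the graph, using formulas that depend on the width. We remove this
dependence at no loss in the width: a single monadic second order formula, with
a fixed number of parameters, defines a tree decomposition of optimal width in
every finite graph. Consequently, a tree automaton for a property of graphs of
treewidth at most $k$ can be translated in polynomial time into a CMSOL-sentence,
whose number of quantifier alternations is bounded by an absolute constant.
\end{abstract}

\section{Introduction}

By a theorem of Courcelle \cite{Cou90}, a graph property that is definable in
counting monadic second order logic (CMSOL) can be recognized by a finite
automaton running on tree decompositions of bounded width. Courcelle conjectured
the converse, in analogy with B\"uchi's theorem on words \cite{Bue60}. The
obstacle is that a sentence sees only the graph. Before it can simulate an
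automaton, it has to define a tree decomposition, from a bounded number of
guessed vertex and edge sets called parameters.

This was first achieved for special classes, among them partial $3$-trees and
$k$-connected partial $k$-trees \cite{Kal00}. Jaffke and Bodlaender \cite{JB15}
proved the conjecture for $k$-outerplanar graphs by defining decompositions of
width $3k+3$. Boja\'nczyk and Pilipczuk then proved the full conjecture
\cite{BP16}. They also showed that, for every $k$, there is a transduction in
monadic second order logic (MSOL) that produces decompositions of optimal width
for the graphs of treewidth at most $k$ \cite[Corollary 2.2]{BP22}, which is the
result closest to ours. Decompositions of bounded width are also definable for
bounded linear cliquewidth \cite{BGP21} and, by recent work of Siebertz, for
bounded cliquewidth \cite{Sie26}. In all of these constructions the formulas
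depend on $k$.

We show that for treewidth no such dependence is needed. There is \emph{one}
MSOL-formula, with a fixed number of parameters, that defines a tree decomposition
of width \emph{exactly} $\tw(G)$ in \emph{every} graph $G$
(Theorem~\ref{thmDecomp}). This gives an efficient form of Courcelle's
Conjecture. The sentence for a recognizable property has size polynomial in $k$
and the size of the automaton, and its number of quantifier alternations depends
on neither (Theorem~\ref{thmMain}). It also follows that `treewidth at most $k$'
is expressed by an MSOL-sentence with $O(\log k)$ symbols.

Several ingredients of the proof adapt known ideas. The use of elimination trees
and of dealternation is due to Boja\'nczyk and Pilipczuk \cite{BP22}, building on
Bodlaender and Kloks \cite{BK96}. We need a version whose bounds depend on the
separator at hand and not on $k$, and obtain it from Thomas's lean decompositions
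\cite{Tho90,BD02}. Our auxiliary decomposition uses closest separators
\cite{Mar06}, the counting argument behind mimicking networks \cite{HKNR98}, and
unbreakable sets \cite{CLPPS19}. The vertex order in Lemma~\ref{lemOrder} follows
the approach of Blumensath and Courcelle \cite{BC14}. Merging adjacent jobs, as in
Lemma~\ref{lemSeq}, is a technique from scheduling \cite{AK78,MS79}. The arithmetic
uses Stockmeyer's nested counters \cite{Sto74} and Nepomnja\v s\v ci\u\i's
simulation of logarithmic space \cite{Nep70}.

Section~\ref{secPrel} fixes notation and recalls standard facts.
Section~\ref{secMain} contains the construction and its consequences, and
Section~\ref{secConc} closes with some remarks.

\section{Preliminaries}\label{secPrel}

\subsection{Graphs and Tree Decompositions}

Graphs are finite, simple and undirected. Until Theorem~\ref{thmDecomp}, the graph
$G=(V,E)$ is connected and has $n$ vertices. We write $N(X)$ for the set of
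vertices outside $X$ with a neighbor in $X$. All constants, including those in
$O(\cdot)$, are absolute.

A \emph{separation} is a pair $(L,R)$ with $L\cup R=V$ and no edge between
$L\setminus R$ and $R\setminus L$. Its \emph{order} is $|L\cap R|$. A set $D$ is
\emph{$f$-unbreakable} if, for every $r$ and every separation of order at most $r$,
one of $L,R$ contains at most $f(r)$ vertices of $D$. Two sets of equal size $t$
are \emph{linked} if they are joined by $t$ disjoint, possibly trivial, paths.

An \emph{$A$--$B$ separator} is a vertex set $S$ that meets all paths from $A$ to
$B$. By submodularity, there is a unique minimum one $S(A,B)$ that is
\emph{closest} to $A$: the set $\reach(A,B)$ of vertices reachable from
$A\setminus S$ in $G-S$ is contained in the corresponding set of every other
minimum separator (see \cite{Mar06}). We have
$S(A,B)=N(\reach(A,B))\cup(A\setminus\reach(A,B))$.

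\begin{definition}[Elimination Tree]
An \emph{elimination tree} of $G$ is a rooted tree $Z$ on $V$ in which the ends of
every edge of $G$ are an ancestor and a descendant. Let $Z_v$ be the set of
descendants of $v$, including $v$. We put $\partial v=N(Z_v)$, call $|\partial v|$
the \emph{cost} of $v$, and call $\partial v\cup\{v\}$ the \emph{bag} of $v$. The
\emph{width} of $Z$ is the largest cost. The tree is \emph{reduced} if every $Z_v$
is connected in $G$.
\end{definition}

The bags form a tree decomposition of the same width, and some reduced elimination
tree has width $\tw(G)$ (see \cite{BP22}). For disconnected graphs one uses
elimination forests. A path of $Z$ is \emph{vertical} if it runs from an ancestor,
its \emph{top}, to a descendant, its \emph{bottom}.

A linear order of $V$ induces a reduced elimination tree, in which $Z_v$ is the
component of $v$ in the graph induced by $v$ and the later vertices. For reduced
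$Z$, joining every $v$ to all of $\partial v$ gives a chordal graph
$H_Z\supseteq G$, whose cliques are the subsets of bags. An order of a chordal graph
$H$ is \emph{perfect} if the earlier neighbors of every vertex form a clique. We use
three standard facts \cite{Gol80}. Every clique of $H$ is an initial segment of a
perfect order. Every minimal separator of two non-adjacent vertices of $H$ is a
clique. If $H\supseteq G$, then the tree $Z$ induced by a perfect order of $H$
satisfies $H_Z\subseteq H$.

\subsection{Monadic Second Order Logic of Graphs}

As in \cite{JB15}, MSOL quantifies over vertices, edges and sets of these, and CMSOL
can in addition test the size of a set modulo a constant. We call a relation
\emph{definable} if a fixed MSOL-formula, independent of $G$, expresses it for a
suitable choice of a constant number of set parameters. Connectivity, linkedness and
transitive closures of definable binary relations are definable. So is $S(A,B)$,
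because by Menger's theorem minimality is witnessed by disjoint paths.

We write $\NL$ for nondeterministic logarithmic space. On ordered structures, the
$\NL$ queries are exactly those of first order logic with transitive closure on
tuples, and they are closed under complement and composition \cite{Imm99}.

\begin{lemma}\label{lemNL}
Suppose that a linear order of a set $D$ and the relation $|X|=|Y|$ on subsets of
$D$ are definable. Then so is every $\NL$ query about definable relations on $D$.
\end{lemma}

\begin{proof}
It suffices to express the transitive closure of a relation on $d$-tuples. Let
$m=|D|$; for bounded $m$ first order logic is enough. Comparing intervals gives
addition of positions, and sets of equally spaced positions give multiplication.
With $t=\lceil\sqrt m\rceil$, a position is a pair of digits in base $t$. A set codes
$\lfloor m/t\rfloor$ such digits by having one element in each block of $t$ positions.
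Hence $2d$ sets can code any walk of at most $m^{1/3}$ steps. Nesting this $3d$ times
expresses reachability.
\end{proof}

\subsection{Tree Automata for Graphs of Bounded Treewidth}

Consider graphs in which some vertices carry distinct labels from $\{0,\dots,k\}$.
A \emph{$k$-term} is built from constants for the empty graph, a labeled vertex and
an edge with labeled ends, by two kinds of operations. The operation $\mathrm{fg}_i$
removes the label $i$, and $\oplus$ takes a disjoint union and identifies equally
labeled vertices. The unlabeled values of $k$-terms are the graphs of treewidth at
most $k$. A \emph{$k$-automaton} is a deterministic bottom-up tree automaton on
$k$-terms, given by its transition tables. It \emph{recognizes} a property $P$ if it
accepts exactly the terms whose value is unlabeled and has $P$.

\section{The Main Result}\label{secMain}

Parameters provide only a constant number of bits per vertex and edge, so we have to
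find an optimal elimination tree with a short code that a formula can read. We first
show that MSOL can count in unbreakable sets (Section~\ref{secCount}). We then
partition $G$ into clusters, each of which can store a code and run $\NL$ algorithms
on it (Section~\ref{secClusters}). Next we choose an optimal tree that passes between
clusters only rarely (Section~\ref{secLean}), cut it into fragments
(Section~\ref{secJobs}), and rearrange the fragments so that their codes fit into the
clusters (Section~\ref{secRearr}). Section~\ref{secDefine} puts the parts together.

\subsection{Counting in Unbreakable Sets}\label{secCount}

\begin{lemma}\label{lemCount}
Let $f(r)=2^{2^{c(r+1)}}$ for a constant $c$. There is a formula that, given an
$f$-unbreakable set $D$ with a definable linear order, expresses $|X|=|Y|$ for
$X,Y\subseteq D$.
\end{lemma}

\begin{proof}
The formula guesses a non-empty set $W$ and a certificate. We build a sequence of
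tests, each of which implies $|X|=|Y|$ whatever is guessed, and show that the last
one succeeds for suitable guesses whenever $|X|=|Y|$. We may assume $|D|>3f(1)$. Let
$\theta$ be the largest integer with $3f(\theta)<|D|$.

\emph{The set $W$.} Call a separation $(L,R)$ of order at most $\theta$ \emph{small}
if $|L\cap D|\le f(\theta)$. Exactly one of $(L,R)$ and $(R,L)$ is small. Choose a
small $(L,R)$ maximizing $|L|-|R|$, and let $W=L\cap R$. Then $|W|=\theta$, as
otherwise a vertex could be added to $L$. Let $(L',R')$ be small of order $r$. If
$(L\cup L',R\cap R')$ has order at most $\theta$, then it is small and so equals
$(L,R)$. Its order is therefore at least $\theta$, and by submodularity
$(L\cap L',R\cup R')$ has order at most $r$. This gives $|W\cap L'|\le r$. By Menger's
theorem, subsets of $W$ of equal size are linked.

Call a set \emph{independent} if it is linked to a subset of $W$. This defines a
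matroid \cite{Oxl11}, without loops as $G$ is connected. A set $X\subseteq D$ of rank
$\rho<\theta$ is separated from $W$ by a separation of order $\rho$. The side containing
$W$ is not the small one, so $|X|\le f(\rho)$. For every rank $\rho$ we thus have
\begin{equation}\label{eqRank}
|X|\le 3f(\rho+1).
\end{equation}
Let $E_0$ be the threefold composition of linkedness. It holds for any two independent
sets of equal size.

\emph{A tree of intervals.} The \emph{bin} of an interval of $D$ is its basis chosen
greedily from the left. Its \emph{children} are the maximal subintervals avoiding the
bin. Starting from $D$, we get a tree of intervals whose bins partition $D$. Every
interval has its left end in its bin. This tree is definable. Indeed, let $B_\ell$ be
the greedy basis of all elements from $\ell$ on, and let $\Lambda(p)$ be the set of left
ends of the tree intervals containing $p$. Then $\Lambda(p)$ starts with $\min D$ and
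ends with its first element $\ell$ such that $p\in B_\ell$. Every other element $\ell$ is
followed by the successor of $\max\{q\in B_\ell:q<p\}$. These conditions are expressible
and determine $\Lambda(p)$. The sets $\Lambda(p)$ determine the tree and its bins.

\emph{Small sets.} The test $E_1(X,Y)$ lists the bins meeting $X\cup Y$ by their least
elements. In each of them it guesses, in unary, how many elements of $X$ and of $Y$ have
been seen so far. It checks the increments and the equality of the totals by $E_0$. This
works if $|X|\le t$, where $t$ is the least size of these bins.

The test $E_{i+1}$ accepts if $E_i$ does, or if $X$ and $Y$ can be cut into consecutive
blocks of a common length and two equally long remainders, such that the blocks of each
set carry the binary numbers $0,1,2,\dots$ and the two last numbers agree. Lengths are
compared, and digit positions matched, by $E_i$; every position must have a match. If
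$E_i$ works for the subsets of $X\cup Y$ of size at most $t'$, then $E_{i+1}$ works up to
size $2^{t'}$. By \eqref{eqRank}, there is a constant $j$ such that $E_j(X,Y)$ works
whenever all bins meeting $X\cup Y$ belong to intervals of length at least $\sqrt{|X|}$.

\emph{Arbitrary sets.} We partition the tree into connected \emph{groups}, from the top.
The group of an interval $I$ of length $m$ consists of the bins of all its descendants of
length at least $\sqrt m$, including $I$. We continue with the maximal remaining
intervals. Each of these directly follows an element of the group. If the group has $M$
elements, then $m\le M+M\sqrt m$, and so $m\le4M^2<8^M$. The test $E_j$ works for all
subsets of a group. It also works between a subset of a child group and a subset of its
parent group.

The certificate marks the top intervals $I$ of the groups and writes $|X\cap I|$ and
$|Y\cap I|$ in base $8$ on each group. For every group the formula checks the following.
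\begin{itemize}[nosep]
\item Of any two subsets, one is $E_j$-related to a subset of the other. So $E_j$ is
equality of size on the group, and Lemma~\ref{lemNL} applies to it.
\item Every position of a non-zero digit in a child group is matched by $E_j$ to a position
in the group.
\item Each of the two numbers is the group's own count plus the numbers of its children.
This is an $\NL$ query, since the children are indexed by elements of the group.
\end{itemize}
Finally it compares the two numbers of the top group.
\end{proof}

\subsection{A Definable Decomposition into Clusters}\label{secClusters}

Fix a depth-first search tree $F$ of $G$; it is a reduced elimination tree. Let $P_v$ be
the vertex set of the path from the root of $F$ to $v$.

\begin{definition}[Twins, Tiers]
Two non-root vertices $v,w$ are \emph{twins} if $N(F_v)=N(F_w)$. Twins are siblings in
$F$. A class of twins with common neighborhood $N$ is \emph{large} if it has at least
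$2|N|+2$ members, and then its sets $F_w$ are \emph{large subtrees}. Deleting the edges
of $F$ above all large subtrees splits $V$ into \emph{tiers}. For a tier $U$ with top
vertex $w$ we put $\hat U=F_w$. The graph $G^+$ arises from $G$ by making $N$ a clique for
every large class.
\end{definition}

\begin{lemma}\label{lemOrder}
There is a definable relation that linearly orders $U\cup N(\hat U)$ for every tier $U$.
Moreover, every set of ordered pairs that are adjacent in $G^+$ is definable.
\end{lemma}

\begin{proof}
Parameters give $F$, the large classes, and one \emph{first} member of every class. For a
non-first $w$, remove from $F_w$ all sets $F_{w'}$ with $w'$ non-first and strictly below
$w$, and call the rest the \emph{region} of $w$. Regions are pairwise disjoint. Every
$u\in N(F_w)$ has a neighbor in the region of $w$. For if $u$ has a neighbor in a maximal
removed set $F_{w'}$, then it also has one below the first twin of $w'$, and that neighbor
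lies in the region or in a removed set that starts deeper. By marking edges from its region
to $N(F_w)$, each non-first $w$ can thus store a constant number of subsets of $N(F_w)$.

Order siblings that are not twins lexicographically by their neighborhoods, which lie on a
common path of $F$. In a class that is not large, the first member comes first, and the at
most $2|N|$ others are ordered by distinct codes consisting of a vertex of $N$ and a bit.
The resulting preorder traversal of $F$ gives the first claim.

Pairs adjacent in $G$ are stored in two edge sets, oriented by $F$. In a large class, assign
a different non-first member to each $u\in N$. It stores $\{u\}$ and the set of those
$u'\in N$ for which $(u,u')$ is one of the given pairs.
\end{proof}

For $P\subseteq V$, let $K(P)$ be the union of all $S(A,B)$ with $A,B\subseteq P$. This set
contains $P$, grows with $P$, and is definable from $P$. We write $K_v=K(P_v)$.

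\begin{lemma}\label{lemHull}
If $D\cap P=\emptyset$ and $|N(D)|\le r$, then $|K(P)\cap D|\le r3^r$.
\end{lemma}

\begin{proof}
For $A,B\subseteq P$, give each vertex one of three colors, according to whether it lies in
$\reach(A,B)$, in $S(A,B)$, or in neither. We have $|S(A,B)\cap D|\le r$, since this part of
the separator can be replaced by $N(D)$. Suppose that two pairs induce the same colors on
$N(D)$. Exchanging their colorings on $D$ yields a separator for each pair. The total size is
unchanged, so both are minimum. By closeness, the two sets $\reach(\cdot,\cdot)$ contain each
other on $D$. Hence they agree on $D\cup N(D)$, and the two separators agree on $D$. There are
at most $3^r$ colorings of $N(D)$.
\end{proof}

\begin{definition}[Cells]
The \emph{cells} are $V$ and the components of $G[F_v]-K_v$, for all $v\in V$. The
\emph{margin} of a cell $C$ is the set of its vertices that lie in no smaller cell. The
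\emph{bag} of $C$ is its margin together with $N(C)$.
\end{definition}

A component of $G[F_v]-K_v$ is also a component of $G-K_v$, and $K_v$ grows along each branch
of $F$. Thus two cells are either nested, or disjoint and non-adjacent. For $C\ne V$, let
$v(C)$ be the lowest $v$ for which $C$ is such a component, and let $w(C)$ be the child of
$v(C)$ whose subtree contains $C$. The margin of $C$ is the non-empty set $C\cap K_{w(C)}$, and
the bag of $C$ is contained in $K_{w(C)}$. The bag of the cell $V$ consists of the root of $F$.

Every large subtree is a cell. To see this, let $v$ be the parent of a large class with
neighborhood $N$, and suppose that a minimum separator between subsets of $P_v$ meets one of its
subtrees in a vertex $z$. Some path between these subsets meets the separator only in $z$. It can
be rerouted through any other subtree of the class, so the separator meets all of them. Replacing
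its vertices in these subtrees by $N$ gives a smaller separator, a contradiction.

Fix a separation $(L,R)$ of order at most $r$, and put $S=L\cap R$,
\[
f_0=(2r+1)(3^{2r+1}+1),\qquad f_1=r+r(r+1)f_0 .
\]
A cell is \emph{$R$-heavy} if its bag has more than $f_0$ vertices in $R$, and \emph{$L$-heavy}
if it has more than $f_0$ vertices in $L$.

\begin{lemma}\label{lemHeavy}
No cell is both $L$-heavy and $R$-heavy. The margins of all $R$-heavy cells together contain at
most $f_1$ vertices of $L$.
\end{lemma}

\begin{proof}
For a cell $C\neq V$, let $A=P_{v(C)}\cap R$, $B=P_{v(C)}\cap L$ and $S'=S(A,B)$. Then
$|S'|\le r$, and $C$ lies in a component $Q$ of $G-S'$. Suppose that $Q$ avoids $A$. Then
$Q\setminus L$ avoids $P_{v(C)}$ and has all its neighbors in $S\cup S'$. By Lemma~\ref{lemHull},
applied after removing $w(C)$, it contains at most $1+(2r+1)3^{2r+1}$ vertices of $K_{w(C)}$. So
$C$ is not $R$-heavy. In the same way, $C$ is not $L$-heavy if $Q$ avoids $B$. This proves the
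first claim. It also shows that an $R$-heavy cell lies in $\reach(A,B)$.

An $R$-heavy cell that meets $L\setminus R$ contains a vertex of $S$. These cells are therefore
covered by $r$ chains. Consider one chain $C_1\supset C_2\supset\cdots$, with sets $A_i,B_i$ as
above, and put $\kappa_i=|S(A_i,B_i)|$ and $D_i=\reach(A_i,B_i)\setminus R$. The numbers
$\kappa_i$ are non-decreasing and at most $r$. Let $i\le j$ and $\kappa_i=\kappa_j$. Then
$S(A_j,B_j)$ is a minimum $A_i$--$B_i$ separator, so by closeness $B_j$ avoids $\reach(A_i,B_i)$.
Hence $D_i$ avoids $P_{v(C_j)}$, and it has at most $2r$ neighbors. The margins of
$C_i,\dots,C_j$ have their vertices of $L\setminus R$ in $D_i\cap K_{w(C_j)}$, so there are at most
$f_0$ such vertices. Now sum over the $r+1$ values of $\kappa_i$ and the $r$ chains, and add $|S|$.
\end{proof}

Let $g(s)=\gamma s^7$ for a sufficiently large constant $\gamma$.

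\begin{definition}[Clusters]
Going bottom-up, we \emph{select} a cell $C$ if it is $V$, if it is a large subtree, or if at least
$g(|N(C)|)$ of its vertices lie in no smaller selected cell. The selected cells form a tree, whose
nodes are called \emph{clusters}. For a cluster $x$ with cell $X_x$, let $V_x$ be the set of vertices
of $X_x$ in no smaller selected cell, and put $S_x=N(X_x)$ and $B_x=V_x\cup S_x$.

If $X_x$ is neither $V$ nor a large subtree, then the edge $e$ from $x$ to its parent is a
\emph{link}. We put $S_e=S_x$ and $s_e=|S_e|$, and choose a set $\Reg_e\subseteq V_x$ of $g(s_e)$
\emph{registers}. The \emph{domain} $D_x$ of a cluster is the union of $B_x$ and the sets $\Reg_e$
for all links $e$ at $x$.
\end{definition}

The sets $V_x$ partition $V$, and the sets $B_x$ form a tree decomposition. Each $V_x$ lies in one
tier $U$, and then $D_x\subseteq U\cup N(\hat U)$. The clusters of a tier are connected by links. All
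of these objects are definable: mark the registers, and one margin vertex of each selected cell.

\begin{lemma}\label{lemDomain}
There is a constant $c$ such that every domain is $f$-unbreakable for $f(r)=2^{2^{c(r+1)}}$.
\end{lemma}

\begin{proof}
First, apart from large subtrees, at most $3|N|+1$ cells have a given neighborhood $N$. They are
components of $G-N$. At most $|N|$ of them contain the $F$-parent of a vertex of $N$, and the others
are subtrees $F_w$ of a single class of twins.

Second, let $C\subsetneq X_x$ be a cell with $|N(C)|\le t$. We claim that $|D_x\cap C|\le q(t)$ for a
function $q(t)=2^{t^{O(1)}}$. If $C$ is a large subtree, the intersection is empty. If $C$ is contained
in the cell of a child of $x$, it has at most $g(t)$ elements, by the selection rule or the number of
registers. Otherwise $C$ is not selected and contains fewer than $g(t)$ vertices of $V_x$. The children
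of $x$ inside $C$ then have their neighborhoods in a set of size $t'\le g(t)+t$, and so they contribute
at most $2^{t'}(3t'+1)g(t')$ registers.

Now fix $(L,R)$ as above. If $X_x$ is neither $L$-heavy nor $R$-heavy, its bag has at most $2f_0$
vertices and contains the neighborhoods of its maximal subcells. So
$|D_x|\le2f_0+2^{2f_0}(6f_0+1)q(2f_0)$.

Otherwise we may assume that $X_x$ is $R$-heavy, and we bound $|D_x\cap L|$. The set $S_x$ and the
margins of $R$-heavy cells contain at most $f_0+f_1$ vertices of $L$. Any other vertex of $D_x$ lies in
a maximal subcell $C$ of $X_x$ that is not $R$-heavy. The set $N(C)$ belongs both to the bag of $C$ and to
the bag of its $R$-heavy parent, so $|N(C)|\le2f_0$. At most $r$ of these cells meet $S$. Any other one
that meets $L$ has its neighborhood among the $f_0+f_1$ vertices just counted. Hence
\[
|D_x\cap L|\le f_0+f_1+\bigl(r+2^{f_0+f_1}(6f_0+1)\bigr)q(2f_0).
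\]
Both bounds are doubly exponential in $r$.
\end{proof}

Let $m_x$ be the sum of $|V_x|$, of the number of edges of $G^+[B_x]$ with an end in $V_x$, and of
$g(s_e)$ over all links $e$ at $x$. Every vertex and edge counted here is counted for one cluster only,
and every register for two. Lemmas~\ref{lemNL}, \ref{lemCount}, \ref{lemOrder} and~\ref{lemDomain}
therefore give the following.

\begin{corollary}\label{corMachine}
Suppose that every cluster $x$ is given a code of $O(m_x)$ bits. Consider a fixed $\NL$ algorithm whose
input is this code, the ordered domain $D_x$, the set $V_x$, the graph $G^+[B_x]$, and the sets $S_e$ and
$\Reg_e$ of the links at $x$. Its output is definable, for all clusters at once.
\end{corollary}

\subsection{An Optimal Elimination Tree with Few Alternations}\label{secLean}

Call a reduced elimination tree $Z$ \emph{minimal} if it minimizes
\[
\Pi(Z)=\sum_{v\in V}(n+1)^{|\partial v|}=\sum_{K}n^{|K|-1},
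\]
where $K$ ranges over the non-empty cliques of $H_Z$. By the first expression, a minimal tree has width
$\tw(G)$. By the second, every perfect order of its graph $H_Z$ induces a minimal tree with the same graph.
The next lemma is a form of Thomas's leanness \cite{Tho90,BD02}.

\begin{lemma}\label{lemLean}
Let $Z$ be minimal and let $(L,R)$ be a separation of order $r$. No bag of $Z$ has more than $r$ vertices in
each of $L\setminus R$ and $R\setminus L$.
\end{lemma}

\begin{proof}
Suppose that a clique $K$ of $H_Z$ does, and put $K_1=K\setminus R$ and $K_2=K\setminus L$. We may assume that
$Z$ is induced by an order that starts with $K$. Take a separation $(L',R')$ of minimum order $t\le r$ with
$K_1\subseteq L'$ and $K_2\subseteq R'$, together with $t$ disjoint $K_1$--$K_2$ paths. Move $S'=L'\cap R'$ to
the front of the order, and let $Z'$ be the induced tree.

Let $v\in L'\setminus R'$ with $v\notin K$. Then $Z'_v\subseteq Z_v\setminus R'$, and the neighbors of $Z'_v$
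outside $S'$ lie in $\partial v\setminus R'$. For a neighbor in $S'$, follow its path inside $R'$ to $K_2$. This
path starts in $Z_v\cup\partial v$ and ends outside $Z_v$, so it meets $\partial v\cap R'$. Thus the cost of $v$
does not increase. A vertex of $K\setminus R'$ has new cost at most $t+|K|-|K_2|-1<|K|-1$. The same holds with the
sides exchanged, and the vertices of $S'$ have new cost less than $t\le|K|-1$. The last vertex of $K$ had cost
$|K|-1$, so $\Pi(Z')<\Pi(Z)$, a contradiction.
\end{proof}

Let $e$ be a link between a cluster $x$ and its parent $y$. Its two \emph{sides} are $A^e_x=X_x$ and
$A^e_y=V\setminus(X_x\cup S_e)$. For either end $z$ of $e$, we call $A^e_z$ the \emph{near side} of $z$ and write
$\bar A^e_z$ for the other one, the \emph{far side}. We will often use that
\begin{equation}\label{eqCross}
\text{a connected set that meets a side of $e$, and is not contained in it, meets $S_e$.}
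\end{equation}

Suppose that every large subtree is a set $Z_v$, so that every tier $U$ induces a subtree of $Z$. For a set $S$
associated with a cluster or link of $U$, the \emph{skeleton} $\sk(S)$ is the subtree formed by all $v\in U$ with
$Z_v\cap S\ne\emptyset$. A vertex \emph{branches} in a skeleton if it has at least two children in it. Let $M_e$ be
the set of edges of $\sk(S_e)$ that join the two sides of $e$, have an end in $S_e$, or have an end that branches in
$\sk(S_e)$.

\begin{lemma}\label{lemAlt}
There is a minimal tree $Z$ in which every large subtree is a set $Z_v$ and $|M_e|=O(s_e^3)$ for every link $e$.
\end{lemma}

\begin{proof}
Take a minimal tree and its chordal graph $H$. The neighborhood $N$ of a large class is a clique of $H$. Otherwise a
minimal separator of two vertices of $N$ in $H$ would be a clique meeting $2|N|+2$ subtrees of the class, contrary to
Lemma~\ref{lemLean}. For each tier $U$, take a perfect order of $H[U\cup N(\hat U)]$ that starts with $N(\hat U)$. List
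the tiers from the top down, each in this order. The result is a perfect order of the union of these graphs, which lies
between $G$ and $H$. So it induces a minimal tree. Each $\hat U$ is connected and comes after $N(\hat U)$, so it is a
set $Z_v$.

We now process the links of each tier bottom-up. Let $e$ be a link with sides $A,B$, and put $S=S_e$ and $s=s_e$. Delete
from $\sk(S)$ the vertices of $S$ and the branching vertices. This leaves at most $2s$ vertical paths, along each of which
$\partial v\cap S$ can only shrink. Delete also the vertices $v$ for which this set differs from that of their skeleton
child. In total $O(s^2)$ vertices are deleted, and $O(s^2)$ paths remain.

Let $v_1,\dots,v_t$ be one of these paths and $v_{t+1}$ the skeleton child of $v_t$. Each set
$Z_{v_i}\setminus Z_{v_{i+1}}$ is connected and avoids $S$, so it lies in $A$ or in $B$. Consider any shuffle of the
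$A$-vertices and the $B$-vertices of the path that keeps the order within each side. Every $v_i$ keeps its children off the
skeleton. The result is an elimination tree. It is reduced, since $v_i$ has a neighbor in a later set of its own side or in
$Z_{v_{t+1}}$. Along the new path, $\partial v\cap S$ is constant, $\partial v\cap A$ depends only on how many $A$-vertices
have been passed, and likewise for $B$.

A \emph{run} is a maximal subpath within one side. Let its \emph{change} be the difference between the cost just after it and
the cost at its top. Suppose that a run of change $\delta\ge0$ is directly followed by one of change $\delta'\le0$. Exchanging
them lowers the costs on the second run by $\delta$ and those on the first by $-\delta'$. By minimality, $\delta=\delta'=0$.
Thus the negative runs come first, then the zero runs, then the positive ones. By Lemma~\ref{lemLean}, one of
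$\partial v_1\cap A$ and $\partial v_1\cap B$ has at most $s$ elements. Runs alternate between the sides, so at most $2s+1$ are
negative. The same argument at $v_{t+1}$ bounds the number of positive runs. Leaving the first and the last run in place, we sort
the other zero runs by side. This changes no cost and leaves $O(s)$ runs.

If $x$ is the lower end of $e$, then $\sk(S_e)\cap X_x$ now has $O(s^3)$ components in $Z$. Large subtrees are still sets $Z_v$.
Let $e'$ be a link of the tier processed earlier, with lower end $x'$. Then $X_{x'}$ lies in one side of $e$, say $A$, and
$S_{e'}\subseteq A\cup S$. Our changes preserve the ancestor relation on $A\cup S$ and all tree edges within $A$. So the number of
components of $\sk(S_{e'})\cap X_{x'}$ does not grow. Since $\sk(S_e)$ has at most $s_e$ leaves, the bound on $|M_e|$ follows at the
end of the process.
\end{proof}

\subsection{Jobs and Fragments}\label{secJobs}

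Fix the tree $Z$ of Lemma~\ref{lemAlt}. In this section, all clusters belong to one tier $U$. Let $x\ne y$ be clusters, and let $e$ and
$e'$ be the first and the last link on the path from $x$ to $y$. Then $A^e_x\subseteq\bar A^{e'}_y$ and $A^{e'}_y\subseteq\bar A^e_x$.
Lemma~\ref{lemLean}, applied to whichever of $S_e$ and $S_{e'}$ is smaller, shows that
\begin{equation}\label{eqExcl}
\text{no bag of $Z$ has more than $s_e$ vertices in $A^e_x$ and more than $s_{e'}$ in $A^{e'}_y$.}
\end{equation}
We call a vertex $v$, and the edge of $Z$ above it, \emph{thick for $(x,e)$} if $|\partial v\cap A^e_x|>s_e$.

\begin{definition}[Jobs]
The skeleton $\sk(B_x)$ is partitioned into vertical paths, the \emph{jobs} of $x$. Each of its vertices that lies in $B_x$ or branches in
it is a job by itself. Every other skeleton vertex lies in a far side of $x$. The maximal paths of such vertices within one far side are
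the remaining jobs, called \emph{strings}. The skeleton edges between different jobs are the \emph{local edges} of $x$.

A job in $\bar A^e_x$ is a \emph{far job through $e$}. These jobs and the vertices of $S_e$ form the set $\Gamma^e_x$. A job is
\emph{foreign through $e$} if it is a far job through $e$, or if it lies in $S_e$ and $e$ leads to the parent of $x$.
\end{definition}

The local edges arrange the jobs in a tree, where each job is attached to the bottom of its parent. Every edge of $M_e$ is local for both
ends of $e$. By \eqref{eqCross}, a vertex of a far job through $e$ lies in $\sk(S_e)$, and so do its children in $\sk(B_x)$. Hence every
local edge at such a job is in $M_e$. It follows that $|\Gamma^e_x|=O(s_e^3)$, and we choose $\gamma$ so that $|\Gamma^e_x|\le g(s_e)$.
Note also that $\partial v\cap A^e_x$ is the same for all vertices $v$ of a string through $e$ and for the skeleton child of its bottom,
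because the corresponding sets $Z_v$ differ only within the far side.

\begin{definition}[Cut Edges, Fragments]
A local edge from a vertex $p$ to its child $v$ is a \emph{cut edge} of $x$ if
\begin{enumerate}[label=(\alph*),nosep]
\item $p\in S_x$ and $Z_v\cap S_x=\emptyset$, or
\item it lies in $M_e$ for a link $e$ at $x$ and is not thick for $(x,e)$.
\end{enumerate}
Delete the cut edges from $\sk(B_x)$. The components with at least two jobs are the \emph{fragments} of $x$.
\end{definition}

Let $J$ be a job of a fragment that is foreign through $e$. The uncut local edges at $J$ lie in $M_e$ and are thick for $(x,e)$, and there
is at least one. Therefore all vertices of $J$ are thick for $(x,e)$. If $J$ is a string, so is the local edge below it.

Let $H_x$ be the graph obtained from $G[\hat U\cup B_x]$ by contracting each job, together with the subtrees of $Z$ that hang from it off
the skeleton, into one node. Edges within $B_x\setminus U$ are omitted. The tree of jobs is a reduced elimination tree of the part of $H_x$
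formed by the jobs. A hanging subtree lies in a far side, or it is a large subtree whose neighborhood lies in $B_x$. So every edge of $H_x$
joins two members of one set $\Gamma^e_x$, or is an edge of $G^+[B_x]$ with an end in $V_x$. In particular, $H_x$ has $O(m_x)$ nodes and edges.

For the lower end $v$ of a cut edge, put
\[
b(v)=|\partial v\cap B_x|+\sum_e\min\bigl(|\partial v\cap\bar A^e_x|,\,|\Gamma^e_x|\bigr),
\]
where $e$ ranges over the links at $x$. This bounds the number of neighbors in $H_x$ of the subtree of jobs rooted at $v$.

Let $J$ be a job of a fragment $\Phi$. Write $\hat J$ for the set $Z_{\tp(J)}$ minus the subtrees of the child jobs of $J$ in $\Phi$. Let $d(J)$
be the number of vertices of $\Phi$ above $J$ with a neighbor in $\hat J$. We define
\[
p(J)=1+2\sum_{e:\,J\in\Gamma^e_x}s_e,\qquad
w(J)=p(J)+d(J)+2\sum_v b(v),
\]
where the last sum is over the cut edges leading from $J$ down to a vertex $v$. We call $w(J)$ the \emph{weight} of $J$. Let $h(J)$ be the maximum
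of $|\partial\,\tp(J')\cap\Phi|$ over the jobs $J'$ on the path from the root job of $\Phi$ to $J$, inclusive. We call $J$ \emph{anchored} if
$h(J)\le w(J)$. The root job is anchored.

\begin{lemma}\label{lemBudget}
The sum of $b(v)$ over all cut edges of $x$, and the sum of $w(J)$ over all jobs in fragments of $x$, are $O(m_x)$.
\end{lemma}

\begin{proof}
A cut edge of type (b) has at most $2s_e$ vertices of $\partial v$ outside $\bar A^e_x$, so $b(v)\le2s_e+|\Gamma^e_x|$. There are $O(s_e^3)$ such edges
for each $e$. The subtrees $Z_v$ for type (a) are disjoint, so their terms $|\partial v\cap B_x|$ sum to at most $|E(H_x)|$. Their term for $e$ is non-zero
only if $Z_v$ meets $S_e$, by \eqref{eqCross}, and this happens at most $s_e$ times.

It remains to bound the sum of the $d(J)$. A job with one vertex contributes at most its degree in $H_x$. A string through $e$ in a fragment has degree at
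most $|\Gamma^e_x|$. Its vertices with a neighbor in a lower set $\hat J$ lie in the bag of its bottom. That vertex is thick, so by Lemma~\ref{lemLean}
there are at most $s_e$ of them. The total is at most $|E(H_x)|+\sum_e s_e|\Gamma^e_x|^2=O(m_x)$.
\end{proof}

Fragments of one cluster are disjoint. Fragments of different clusters can overlap, but only in the following way.

\begin{lemma}\label{lemOverlap}
Let $\Phi$ and $\Psi$ be fragments of different clusters with $I=\Phi\cap\Psi\ne\emptyset$. After possibly exchanging their roles, $I$ is contained in one job
$J$ of $\Phi$ and contains the root of $\Psi$. If $J$ is a string, then the lowest vertex of $I$ is the bottom of an anchored job of $\Psi$.
\end{lemma}

\begin{proof}
Let $\Phi,\Psi$ belong to $x,y$, with $e,e'$ as in \eqref{eqExcl}. Let $O_x$ be the union of the sets $V_z$ over the clusters $z$ in the component of $x$ after
deleting $e$ from the tree of clusters. Define $O_y$ likewise with $e'$. These sets are disjoint. A vertex of $I\setminus O_x$ lies in a job of $x$ that is foreign
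through $e$, so it is thick for $(x,e)$. The same holds for $y$. By \eqref{eqExcl}, no vertex is thick for both. Nor can a vertex be thick for one and its parent
for the other, since both boundaries lie in the bag of the parent. As $I$ is a subtree of $Z$, we may assume that all its vertices are thick for $(x,e)$ and none
for $(y,e')$. Then $I\subseteq O_y\subseteq A^{e'}_y\cup S_{e'}$, and $I$ lies in jobs of $x$ that are foreign through $e$.

\emph{Claim.} Let $\varepsilon\in M_e$ be thick for $(x,e)$ and have an end in $I$. If $\varepsilon$ lies in $\sk(B_y)$, then it is a cut edge of $y$.

The subtree below $\varepsilon$ meets both $S_e$ and $B_y$, so it meets $S_{e'}$ by \eqref{eqCross}. If $\varepsilon$ is not contained in $A^{e'}_y$, then
$\varepsilon\in M_{e'}$. Otherwise it is contained in $\bar A^e_x$, so one of its ends branches in $\sk(S_e)$. By \eqref{eqCross} that end branches in $\sk(S_{e'})$,
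and again $\varepsilon\in M_{e'}$. By \eqref{eqExcl}, $\varepsilon$ is not thick for $(y,e')$. This proves the claim.

The claim shows that no local edge of $x$ lies within $I$, so $I$ is contained in one job $J$. If the top of $I$ were not the root of $\Psi$, it would be the root of
$\Phi$. The edge above it would then lie within $\Psi$, contrary to the claim.

Let $J$ be a string, let $v$ be the lowest vertex of $I$, and let $J'$ be the job of $\Psi$ containing $v$. Each set $\partial u\cap\Psi$ with $u\in I$ lies in
$I\subseteq\bar A^e_x\cap(A^{e'}_y\cup S_{e'})$. Since $u$ is thick for $(x,e)$, Lemma~\ref{lemLean} and \eqref{eqExcl} give
\[
h(J')\le\min(s_e,2s_{e'}).
\]
If $v\in S_{e'}$, then $J'=\{v\}$ and $w(J')\ge2s_{e'}$, so $J'$ is anchored. Otherwise $v\in A^{e'}_y$. Let $v'$ be the child of $v$ in $\sk(B_x)$. It is thick for
$(x,e)$, and it lies in $\sk(S_{e'})$ by \eqref{eqCross}. Moreover $v'\notin\Psi$: this follows from the choice of $v$ if $v'\in J$, and from the claim if $v'\notin J$.
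So $vv'$ is a cut edge of $y$, and $v$ is the bottom of $J'$. For this cut edge $b(v')\ge\min(s_e,s_{e'})$, so again $w(J')\ge h(J')$.
\end{proof}

\subsection{Rearranging the Fragments}\label{secRearr}

We begin with two coding lemmas. In both, the algorithm is given an arbitrary linear order of the nodes. Numbers are written in unary unless stated otherwise.

\begin{lemma}\label{lemCuts}
Let $T$ be a reduced elimination tree of a graph $H$, and let $\mathcal C$ be a set of non-root nodes. There is a code of
$O\bigl(|V(H)|+|E(H)|+\sum_{v\in\mathcal C}|N(T_v)|\bigr)$ bits from which, given $H$, an $\NL$ algorithm computes $\mathcal C$ and, for each $v\in\mathcal C$, the set
$T_v$ and the parent of $v$.
\end{lemma}

\begin{proof}
Let $\ell(z)$ be the number of $v\in\mathcal C$ with $z\in T_v$. Then $T_v$ is the component containing $v$ of the subgraph induced by $\{z:\ell(z)\ge\ell(v)\}$. The sets
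$T_v$ are connected, and any two are nested or disjoint. So $H$ has a spanning tree in which all of them are connected. At most $|N(T_v)|$ of its edges leave $T_v$. Hence
the absolute differences of $\ell$ along its edges sum to at most $\sum_{v\in\mathcal C}|N(T_v)|$. The code lists $\mathcal C$, the root, the spanning tree and the signed
differences, which determine $\ell$. It also gives the position of the parent of each $v\in\mathcal C$ within $N(T_v)$.
\end{proof}

Consider items $1,\dots,t$ with integers $a_i,b_i\ge0$. In an ordering of the items, the \emph{height} before an item is the sum of $a_j-b_j$ over the earlier items $j$. The
\emph{peak} of the ordering is the maximum over all $i$ of $a_i$ plus the height before $i$.

\begin{lemma}\label{lemSeq}
Let a digraph on the items be given whose arcs $i\to j$ satisfy $i<j$, and let $m$ be its number of arcs. There is a code of $O(t+m+\sum_ia_i)$ bits from which, given the
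digraph, an $\NL$ algorithm computes an ordering that respects all arcs and has peak at most that of $1,\dots,t$.
\end{lemma}

\begin{proof}
Let $\pi$ be the peak of $1,\dots,t$. Add a first item with arcs to all others and a last item with arcs from all others. We merge items into \emph{blocks} in phases
$0,1,2,\dots$. Each merge labels one arc between the two merged blocks with the number of the phase. So the blocks after phase $q$ are the weak components of the arcs with
labels at most $q$. An ordering of a block is \emph{allowed} if it respects the arcs and keeps all blocks of earlier phases contiguous.

We maintain a sequence of blocks that respects the arcs. Each \emph{inner} block, that is, each block other than the first and the last, has numbers $a,b\ge0$ with three
properties: $a-b$ is its total change of height, every allowed ordering of it has peak at most $a$, and $a$ plus the height before it is at most $\pi$. On the two outer blocks,
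allowed orderings stay within the bound $\pi$. Before phase $2j$, all inner blocks have $a,b\ge j$.

In phase $2j$ we treat the inner blocks $M$ with $a_M=j$, from left to right. Move $M$ to the left until it directly follows a block $Q$ that has an arc into $M$, and merge the
two. The move is harmless, since $M$ does not raise the height, and every block it passes has $a>j$. If $Q$ is inner, the merged block gets the numbers $a_Q$ and $b_Q+b_M-j$.

Consider all blocks merged in this phase into a block $Q$ of the previous phase. They are reachable from $Q$, so $Q$ comes first in every allowed ordering. Whatever their order,
each of them starts no higher than the end of $Q$ and rises by at most $j$. For inner $Q$ this stays within $a_Q$, because $b_Q\ge j$. For the first block it stays within $\pi$,
because the first block merged into $Q$ did. So the invariants hold, and now all inner blocks have $a>j$.

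Phase $2j+1$ is the mirror image. The inner blocks with $b=j$ are treated from right to left and moved to the right. Afterwards all inner blocks have $a,b>j$.

A merge in phase $2j$ or $2j+1$ lowers the sum of $a$ over the inner blocks by at least $j$. Thus eventually only the outer blocks remain, and the labels sum to at most
$t+2\sum_ia_i$. The code lists the labels. To compare two items, the algorithm finds the first phase after which they share a block. It compares their blocks of the previous phase
by the number of such blocks from which they are reachable inside the common block, and breaks ties by least elements. Items that never share a block are compared by their outer
blocks. This ordering is allowed on both outer blocks.
\end{proof}

\begin{lemma}\label{lemRearr}
There is an elimination tree $Z^*$ of width $\tw(G)$ with the following properties.
\begin{enumerate}[label=(\roman*),nosep]
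\item Every vertex keeps its parent in $Z$, unless it is the top of a non-root job of a fragment. In that case its parent is the bottom of a job of the same fragment. Large
subtrees are subtrees of $Z^*$.
\item Every cluster $x$ has a code of $O(m_x)$ bits from which an algorithm as in Corollary~\ref{corMachine} computes the following. For each cut edge, it finds the two incident
jobs and the set of jobs below the edge in $Z$. For each non-root job of a fragment, it finds the job containing the $Z^*$-parent of its top.
\end{enumerate}
Here jobs in $B_x$ are named by their vertices, and far jobs through $e$ by registers of $e$.
\end{lemma}

\begin{proof}
We rearrange the fragments of all clusters one at a time, in order of non-increasing depth of their roots in $Z$. Call a fragment \emph{intact} in the current tree if the following
hold.
\begin{itemize}[nosep]
\item Each of its jobs is a vertical path with its original vertex set, top and bottom, and the jobs are joined by their original edges.
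\item The top and the bottom of each job have their original sets of descendants.
\item The largest cost on each job is at most its original value.
\end{itemize}
The sets $\hat J$ and the numbers $w(J),h(J)$ always refer to $Z$. In an intact fragment, the current bag of a vertex $v\in J$ contains at most $p(J)$ vertices of $J$. This is clear
for a single vertex. On a string through $e$, the set $\partial v\cap A^e_x$ is the same as at the top and at the bottom, so it has its original value. By Lemma~\ref{lemLean}, the
original costs on the string exceed the size of this set by at most $2s_e$. Hence $|\partial v\cap J|\le2s_e$.

\medskip\noindent
\textbf{I. Rearranging one fragment.} Let $\Phi$ be an intact fragment of $x$. Let $w^*(J)$ be the total weight of $J$ and its descendants in $\Phi$. Take all anchored jobs and all
lowest jobs with $h(J)\le w^*(J)$, and close this set under lowest common ancestors. We call the resulting jobs \emph{fixed}. The subtrees of the lowest jobs just chosen are disjoint.
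The added common ancestors can be assigned injectively to chosen jobs below them, and $h$ is non-decreasing downwards. Therefore
\begin{equation}\label{eqFixed}
\sum_{J\text{ fixed}}h(J)\le4\sum_{J\subseteq\Phi}w(J).
\end{equation}
The other jobs form \emph{chains}, which are the paths between consecutive fixed jobs, and \emph{light subtrees}, which are the maximal subtrees without a fixed job. The top job $J_0$
of a light subtree satisfies $w^*(J_0)<h(J_0)$. In the following operations, a job $J$ always moves together with $\hat J$.

\emph{Light subtrees.} Draw an arc from a job $J$ to a descendant $J'$ if $\hat J$ and $\hat J'$ are adjacent in $G$. Sort the jobs of the subtree by the number of jobs from which they
are reachable, breaking ties by names. Concatenate them in this order into one vertical path, attached where the subtree was. This yields an elimination tree.

Let $v$ lie on the new path. At most $\sum d(J)$ vertices of $\partial v$ lie in $\Phi$ above the subtree. At most $p(J)$ lie in any job $J$ of the subtree, since they belong to the
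former bag of $v$ or of the bottom of $J$. So $|\partial v\cap\Phi|\le w^*(J_0)<h(J_0)$. Let $J'$ be a job at which the maximum $h(J_0)$ is attained. The vertices of $\partial v$ outside
$\Phi$ belong to the former set $\partial\,\tp(J')$. Hence the cost of $v$ is less than the former cost of $\tp(J')$.

\emph{Chains.} Let $J_1,\dots,J_t$ be a chain and $J_{t+1}$ the fixed job below it. Put $Y_i=Z_{\tp(J_i)}\setminus Z_{\tp(J_{i+1})}$ for $i\le t$, and $Y_{t+1}=Z_{\tp(J_{t+1})}$. These sets
are unions of nodes of $H_x$. For a vertex $u$ on or above the chain, let $Q(u)$ be the set of those $i$ for which $Y_i$ contains $u$ or a neighbor of $u$ below $u$. For $i<j\le t$, draw
an arc $i\to j$ if
\begin{enumerate}[label=(\arabic*),nosep]
\item $Y_i$ and $Y_j$ contain nodes that are adjacent in $H_x$ or belong to a common $\Gamma^e_x$, or
\item $i\in Q(u)$ and $j=\max Q(u)$ for some $u\in B_x$.
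\end{enumerate}
If $u\notin B_x$, then $u$ lies in a far side, and rule (1) joins all indices of $Q(u)$ up to $t$. So for every $u$, an ordering that respects the arcs keeps $\max Q(u)$ last in $Q(u)$.
If $u\in J_i$, it also keeps $i$ first.

Permuting the chain according to such an ordering therefore gives an elimination tree. Each vertex enters the boundary $\partial v$ and leaves it in the same sets $Y_i$ as before. Let
$\delta_i$ be the cost of $\tp(J_{i+1})$ minus that of $\tp(J_i)$ before the permutation. Afterwards, the cost of $v\in J_i$ is the sum of the former cost of $\tp(J_1)$, of the $\delta_j$
of all jobs placed before $J_i$, and of an offset that does not depend on the ordering. Let $a_i$ be the maximum of $\delta_i$ and the offsets on $J_i$, and put $b_i=a_i-\delta_i$. Then
$0\le a_i\le p(J_i)$ and $b_i\ge0$. We use the ordering of Lemma~\ref{lemSeq}. It does not increase the largest cost on the chain together with $\tp(J_{t+1})$.

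In summary, the step for $\Phi$ does not increase the width and changes parents only as stated in (i). A vertex keeps its set of descendants unless it lies in a non-fixed job of $\Phi$.
The path from the root of $\Phi$ to the bottom of any fixed job keeps its vertex set and its ends, and its largest cost does not increase.

\medskip\noindent
\textbf{II. Later fragments stay intact.} Let $\Psi$ be rearranged while $\Phi$ is still waiting. If they are disjoint, $\Phi$ is unaffected. Otherwise we apply Lemma~\ref{lemOverlap}.

Suppose first that $\Phi\cap\Psi$ lies in a job $J$ of $\Phi$ and contains the root of $\Psi$. If $J$ is not a string, it consists of that root, which keeps its parent and its
descendants. If $J$ is a string, then $\Phi\cap\Psi$ is the path from the root of $\Psi$ to the bottom of a fixed job of $\Psi$. In both cases $\Phi$ stays intact by the summary above.

Suppose instead that $\Phi\cap\Psi$ lies in a job of $\Psi$ and contains the root of $\Phi$. By the order of processing, the two roots coincide. So this job is the root job of $\Psi$, which
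is not changed.

Thus all steps can be carried out, and we let $Z^*$ be the result. By Lemma~\ref{lemOverlap}, an edge of $Z$ is an uncut local edge of at most one cluster. So the parent of a vertex is
changed in at most one step. The root of a tier in $Z$ keeps its parent and its descendants throughout. This proves (i).

\medskip\noindent
\textbf{III. The code.} The code of $x$ lists the jobs, and the edges of $H_x$ with their directions in $Z$. This takes a constant number of bits for each job, each edge of $G^+[B_x]$ with
an end in $V_x$, and each pair in a set $\Gamma^e_x$. It then describes the cut edges by Lemma~\ref{lemCuts}, using $O(m_x)$ bits by Lemma~\ref{lemBudget}. From this the algorithm obtains
the fragments and the sets $\hat J$, as sets of nodes of $H_x$.

For a fragment $\Phi$, contract each $\hat J$ into one node. The tree of jobs of $\Phi$ is a reduced elimination tree of the resulting graph on these nodes. Each edge of this graph comes
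from an edge of $H_x$ with upper end in $\Phi$, so these graphs have total size $O(m_x)$. Apply Lemma~\ref{lemCuts} to the non-root fixed jobs, the first jobs of the chains and the top jobs
of the light subtrees, and record the type of each. The subtree at a fixed job $J$ has at most $h(J)$ neighbors, and so has the subtree at the first job of the chain directly above $J$. A
light subtree has at most as many neighbors as its weight. By \eqref{eqFixed} and Lemma~\ref{lemBudget}, the total length is $O(m_x)$. The algorithm now knows all chains and light subtrees
as sets of jobs, and where they are attached. It can compute the new order of each light subtree.

Next come the arcs of the chains. A pair of nodes gives an arc of type (1) for at most one chain, namely the chain containing their lowest common ancestor in the tree of jobs. One bit
records its direction. For type (2), we use one bit for each pair $(u,i)$ with $u\in B_x$ and $i\in Q(u)$, $i\le t$, to mark the maximum. Unless $u\in J_i$, such a pair comes from an edge of
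$H_x$ between $u$ and a job of $\Phi$ in $Y_i$, or from a cut edge that leaves such a job downwards and has $u\in\partial v$ at its lower end $v$. Over all chains, there are $O(m_x)$ pairs by
Lemma~\ref{lemBudget}. Finally we append the codes of Lemma~\ref{lemSeq}. They have total length $O(m_x)$, since $a_i\le w(J_i)$.

All lists are written in the order given by the names. Decoding consists of a constant number of rounds of counting and reachability tests, and so it is in $\NL$.
\end{proof}

\subsection{Defining the Tree Decomposition}\label{secDefine}

\begin{theorem}\label{thmDecomp}
There is an MSOL-formula $\phi(u,v)$ with a fixed number of parameters such that, for every graph $G$, some choice of the parameters makes $\phi$ define the ancestor relation of an
elimination forest of $G$ of width $\tw(G)$.
\end{theorem}

\begin{proof}
We treat the components separately, so let $G$ be connected. We define the tree $Z^*$ of Lemma~\ref{lemRearr}. By Corollary~\ref{corMachine}, the information in
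Lemma~\ref{lemRearr}(ii) is definable. It refers to far jobs only by their names, and our remaining task is to find the actual tops and bottoms.

\emph{Passing a name across a link.} Let $e$ be a link between $x$ and $y$, in either direction, and let $v$ be the top or the bottom of a far job of $x$ through $e$. The name of the job,
together with a bit for `top' or `bottom', is a \emph{name of $v$ in $x$}. Suppose that some edge $\varepsilon\in M_e$ at $v$ is a cut edge of $y$. We extend the code of $y$ so that, given
the name, it identifies $v$ as the top or the bottom of one of its own jobs.

Let the \emph{trace} of a local edge of $y$ be the set of members of $\Gamma^e_y$ below it. The trace of $\varepsilon$ is non-empty, so all edges with this trace lie on one vertical path. By
the definition of $M_e$, an end of $\varepsilon$ lies in a member of $\Gamma^e_y$ or branches in $\sk(S_e)$. If this is the upper end, then $\varepsilon$ is the highest cut edge of $y$ with
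its trace. If it is the lower end, then $\varepsilon$ is the lowest. So the trace, written as a bit vector, and two more bits identify $\varepsilon$ and its end $v$. This takes $O(s_e^6)$ bits
for all names through $e$. They are indexed by $\Reg_e$, which lies in the domains of both $x$ and $y$.

We obtain a definable arrow from the name of $v$ in $x$ to the vertex $v$ itself if $v\in B_y$, and to a name of $v$ in $y$ otherwise. A name is a register with a tag from a fixed finite set,
so reachability along arrows is definable.

\emph{Resolving a name.} Let $\varepsilon$ be a local edge of $x$ with an end $v$ in a far job through $e$. Suppose that $\varepsilon$ is thick for $(x,e)$, or that it is a cut edge of every
cluster for which it is local. We claim that the arrows lead from the names of $v$ in $x$ to $v$.

Indeed, $\varepsilon\in M_e$, so it is local for the other end $y$ of $e$. It is a cut edge of $y$, by \eqref{eqExcl} in the first case and by assumption in the second. So the arrow exists. If
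$v\notin B_y$, then $v$ lies in a far job of $y$ through a different link $e''$, and $\varepsilon\in M_{e''}$. The same argument applies to $e''$, since \eqref{eqExcl} holds between $x$ and
every cluster further on. The walk moves away from $x$, so it ends at $v$.

\emph{The parent relation.} Let $v$ and its $Z$-parent lie in the same tier, and let $\varepsilon$ be the edge between them. A parameter records which of the following two cases holds.

If $\varepsilon$ is an uncut local edge of a cluster $x$, then $v$ is the top of a non-root job $J$ of a fragment. The code of $x$ gives the job $J'$ of this fragment whose bottom is the
$Z^*$-parent of $v$. If $J$ is a far job, then $\varepsilon$ is thick. If $J'$ is a far job, then its bottom is incident with a thick local edge: the edge below it if $J'$ is a string, and any
uncut edge at it otherwise. So both names can be resolved.

Otherwise $v$ keeps its parent, and $\varepsilon$ is a cut edge wherever it is local. It is local for the cluster $x$ with $v\in V_x$. The code of $x$ gives the job above $\varepsilon$, and the name
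of its bottom can be resolved.

Finally, mark the root $z$ of each tier $U$ in $Z$. In $Z^*$ its subtree is $\hat U$, all vertices of $N(\hat U)$ are its ancestors, and its parent, if any, is one of them. Add the pairs $(u,z)$ with
$u\in N(\hat U)$ to the parent relation defined above. The reflexive and transitive closure of the result is the ancestor relation of $Z^*$.
\end{proof}

The bags and the parent relation are first order definable from $\phi$, and so is the statement that $\phi$ describes an elimination forest. Thus every graph has an existentially MSOL-definable tree
decomposition of optimal width, in the sense of \cite{JB15}, with the same predicates for all graphs. In the language of \cite{BP22}, a single MSOL-transduction outputs only tree decompositions of its
input graph, and on every graph some output has optimal width.

An elimination forest has width at most $k$ if and only if the vertices can be colored with $\{0,\dots,k\}$ so that no bag contains a color twice. Such a coloring can be written in binary on
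$\lceil\log_2(k+1)\rceil$ sets, which gives the following.

\begin{corollary}
For $k\ge2$, the graphs of treewidth at most $k$ are defined by an MSOL-sentence with $O(\log k)$ symbols and a bounded number of quantifier alternations.
\end{corollary}

Together with Courcelle's Theorem \cite{Cou90}, which supplies the other direction, our main result says that definability equals recognizability uniformly in the width.

\begin{theorem}\label{thmMain}
There are a constant $a$ and a polynomial time algorithm with the following property. Given $k$ and a $k$-automaton recognizing a property $P$, the algorithm outputs a CMSOL-sentence with at most $a$
quantifier alternations whose models are exactly the graphs of treewidth at most $k$ that have $P$.
\end{theorem}

\begin{proof}
Minimize the automaton in polynomial time, and let $Q$ be its set of states. Terms with isomorphic values are not distinguished by any context. So the state of a term now depends only on its value, and
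$(Q,\oplus)$ is a commutative monoid.

The sentence guesses the parameters of $\phi$ and checks that they give an elimination forest $Z$. It guesses a coloring $c$ with $\{0,\dots,k\}$ and checks that $c$ is injective on every bag. By
Theorem~\ref{thmDecomp}, this is possible exactly when $\tw(G)\le k$. Let $G_v$ be the graph on $Z_v\cup\partial v$ formed by the edges with an end in $Z_v$, with $\partial v$ labeled by $c$. It is obtained
by applying $\mathrm{fg}_{c(v)}$ to the $\oplus$-product of the vertex $v$, the edges from $v$ to its ancestors, and the graphs $G_u$ of the children $u$ of $v$.

The sentence guesses the state of every $G_v$ and verifies this equation. If $j$ children have state $q$, their product $q^j$ is determined by $\min(j,|Q|)$ and by $j$ modulo a number at most $|Q|$ that
depends only on $q$. These values are tested by formulas of polynomial size and bounded alternation. The whole product then has $O(k+|Q|)$ factors. Its partial products are guessed, for all $v$ at once,
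in $O((k+|Q|)|Q|)$ sets, and checked against the transition table. In the same way the sentence multiplies the states of the roots and checks that the result is accepting. Its size is polynomial, and its
number of alternations exceeds that of $\phi$ by a constant.
\end{proof}

\section{Conclusion}\label{secConc}

We have shown that one MSOL-formula defines optimal tree decompositions in all graphs. For the $k$-outerplanar graphs of \cite{JB15}, this replaces the width $3k+3$ by the treewidth itself, with formulas and
a number of parameters that are independent of $k$. For all graphs, it makes the passage from automata to sentences polynomial.

Theorem~\ref{thmDecomp} asserts optimal width for some choice of the parameters. Other choices may give wider decompositions, and a prescribed bound $k$ is enforced by $O(\log k)$ further symbols. We have made
no attempt to minimize the number of parameters or the constant $a$. Our proof relies on quantification over edge sets, both to describe disjoint paths and to store the codes. It leaves open whether the dependence
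on $k$ can also be removed from the decompositions for bounded cliquewidth \cite{Sie26}.

\end{document}
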